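\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{indentfirst}
\usepackage{sectsty}
\sectionfont{\large}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}

\title{Optimal thick embeddings of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a closed smooth manifold of dimension $d\ge3$, with bounded geometry and volume $V$, has a 1-thick embedding in a ball of radius $CV^{1/(n-d+2)}$ in $\RR^n$ for each $n\ge 2d+1$, and that this is sharp up to the constant. The previous exponent was $1/(n-d)$. The case $d=3$ answers a question of Gromov and Guth about arithmetic hyperbolic manifolds.
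\end{abstract}

\section*{\centering Introduction}

How much room does a closed manifold need in Euclidean space? Call a smooth submanifold of $\RR^n$ \emph{1-thick} if its normal exponential map is an embedding on the vectors of length at most 1. Given a $d$-manifold $M$ with a bounded-degree triangulation on $V$ vertices, we ask for the smallest ball containing a 1-thick submanifold diffeomorphic to $M$. Problems of this kind go back to Kolmogorov and Barzdin \cite{KB}, who found that the right radius for graphs in $\RR^3$ is $V^{1/2}$. For $n\ge 2d+1$, Gromov and Guth \cite{GG} embedded $d$-dimensional complexes in balls of radius $V^{\frac1{n-d}}(\log V)^{2d+2}$, keeping disjoint simplices a unit distance apart. Manin and Weinberger \cite{MW} obtained the same radius for 1-thick smooth embeddings of manifolds. Portnoy \cite{P} removed the logarithm for maps of complexes which separate disjoint simplices, using sparse maps into the unit lattice.

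For complexes the exponent $\frac1{n-d}$ is optimal. For manifolds, Gromov and Guth proved a lower bound with a smaller exponent. They say that an embedding has \emph{retraction thickness 1} if the unit neighborhood of its image retracts to the image; 1-thick embeddings have this property. They showed that such an embedding of a congruence arithmetic hyperbolic manifold, of dimension at least 3 and volume $V$, needs radius at least $cV^{\frac1{n-1}}$. For 3-manifolds in $\RR^7$ this puts the optimal radius between $V^{1/6}$ and $V^{1/4+\varepsilon}$, and they left open where in this range it lies. Our main theorem closes the gap.

\begin{theorem}\label{main}
Let $d\ge3$ and $n\ge 2d+1$. Let $M$ be a closed connected smooth $d$-manifold which has a smooth triangulation with $V$ vertices, each in at most $D$ simplices. Then $M$ has a 1-thick smooth embedding in a ball in $\RR^n$ of radius
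$$C(n,D)\,V^{\frac1{n-d+2}}.$$
\end{theorem}

A Riemannian manifold of volume $V$, with sectional curvatures in $[-1,1]$ and injectivity radius at least 1, has such a triangulation with $C(d)V$ vertices and $D=D(d)$ \cite{BDG,MW}. So the theorem applies to it. Unlike the embedding in \cite{MW}, ours does not preserve the given metric up to scale and bounded distortion.

Here is the idea of the proof. A cube of side $R=V^{\frac1{n-d+2}}$ has room for $V$ coordinate planes of dimension $d-2$, so the difficulty lies in the cells of dimensions $d$ and $d-1$. We allow ourselves to add 1-handles to $M$, because they can all be cancelled at the end without enlarging the cube. With handles we can remove $d$-cells in pairs, which leaves a manifold that collapses along circles to a $(d-1)$-complex. Suppose $d=3$. We map the 2-cells of this complex to rectangles in coordinate planes. Each plane receives about $R$ rectangles, and over each rectangle lies a solid torus. The interiors of the rectangles are crowded, but their boundaries are not. Now the connected sum of $R$ solid tori is the complement of an $R$-component unlink in $S^3$. We get such an unlink by placing the boundaries of the rectangles at different heights over a single copy of the plane. In this way all $R$ solid tori fit in the room needed for one.

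Our second theorem says that the bound is sharp for all $d$ and $n$.

\begin{theorem}\label{lower}
For each $d\ge3$ there is a closed negatively curved $d$-manifold $M_0$, with connected finite covers $M_i$ of degrees $V_i\to\infty$, for which the following holds. If $M_i$ is embedded with retraction thickness 1 in a ball of radius $R$ in $\RR^n$, then
$$R\ge c(n)\,V_i^{\frac1{n-d+2}}.$$
\end{theorem}

\noindent For $d=3$ this exponent is the one in \cite{GG}, and for $d\ge4$ it is larger. The proof transfers the expansion of a $(d-2)$-dimensional complex to a $d$-manifold.

As an application, consider the congruence covers of a fixed closed arithmetic hyperbolic 3-manifold. By Theorem \ref{main} and the lower bound in \cite{GG}, the optimal radius in $\RR^n$ for a cover of volume $V$ is comparable to $V^{\frac1{n-1}}$ for every $n\ge7$. In particular the answer in $\RR^7$ is $V^{1/6}$.

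Several of our tools have precedents. Sending cells to boxes in sparsely occupied coordinate planes comes from \cite{KB,P}. Lemmas \ref{refine} and \ref{loads} are variants of arguments in \cite{GG}, and the final smoothing follows the scheme of \cite{MW}. Collapsing along circles resembles Turaev's shadows, which were studied quantitatively in \cite{CT}. Ordered systems of cycles like the one in Lemma \ref{cancel} are used in \cite{FH}. Waist inequalities in codimension two for negatively curved manifolds, which are related to Theorem \ref{lower}, appear in \cite{FL,Z}. For thick embeddings of graphs in other targets see \cite{BH,NS}.

The first section defines layouts, a combinatorial form of thick embeddings, and shows how to cancel handles. The second constructs the collapse along circles. The third proves Theorem \ref{main}, and the fourth proves Theorem \ref{lower}.

\section*{\centering Layouts and handles}

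Throughout the paper $k=d-2\ge1$. Manifolds are PL unless we say otherwise. The word \emph{bounded} and the symbol $\lesssim$ refer to constants depending only on $n$ and $D$. Exponents written as $O(1)$ are absolute.

A \emph{complex} is a finite complex of convex polytopes, called cells. It has \emph{bounded degree} if each cell has boundedly many faces and each vertex lies in boundedly many cells. A subdivision is \emph{bounded} if it cuts each cell into boundedly many cells. Unit cubes are cubes of the integer lattice. Given a map $F:P\to\RR^n$, a family of subsets of $P$ has \emph{bounded overlap} if each unit cube meets the images of boundedly many of them.

\begin{definition}
A layout of side $R$ of a polyhedron $P$ is a triangulation of $P$ together with a simplexwise linear map to a cube of side $R$ in $\RR^n$, such that the simplices have bounded overlap and their images have bounded diameter.
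\end{definition}

Most of our work goes into the following statement.

\begin{theorem}\label{layout}
Let $3\le d<n$, and let $M$ be a closed connected PL $d$-manifold triangulated with $V$ vertices, each in at most $D$ simplices. Then $M$ has a layout of side $\lesssim V^{\frac1{n-k}}$.
\end{theorem}

In proving it we may assume that $V$ is large. We use three elementary facts freely. First, there are finitely many complexes of bounded size up to isomorphism, so a PL construction on a piece of bounded size can be made with boundedly many simplices. Second, a bounded subdivision of a subcomplex extends, by coning, to a bounded subdivision of the complex. Third, a complex $S$ can therefore be joined to any bounded subdivision of itself by a collar which is a bounded subdivision of $S\times[0,1]$.

\begin{lemma}\label{refine}
Let $P$ be a complex of bounded degree, and let $F:P\to\RR^n$ be affine on cells. Call the sets $c\cap F^{-1}(Q)$, for cells $c$ and unit cubes $Q$, tiles. Let $\mathcal A$ be a family of convex polytopes with boundedly many faces, each lying in a cell, and suppose that each tile meets boundedly many of them. Then $P$ has a bounded-degree triangulation in which the tiles and the members of $\mathcal A$ are subcomplexes, and each tile has boundedly many simplices.
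\end{lemma}

\begin{proof}
The tiles and their faces form a complex of bounded degree. In each tile choose boundedly many hyperplanes which cut out its intersections with the members of $\mathcal A$. Cut the relative interior of each face by the hyperplanes of all tiles containing that face. This partitions $P$ into relatively open polytopes, and the boundary of each is a union of boundedly many others. Triangulate them by coning, in order of increasing dimension.
\end{proof}

In particular, if $\mathcal A$ has bounded overlap then the union of its members has a layout. We can also glue layouts of manifolds along boundary components. It suffices that the gluing map move images a bounded distance and be linear on a covering family of simplices with bounded overlap. Indeed, the two boundary triangulations then have a common bounded subdivision, and we join them by collars.

Let $Y$ be a simplicial complex with ordered vertices. Its \emph{staircase subdivision} $Y^{[N]}$, the geometric form of the Alexander--Whitney diagonal, has cells
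$$\beta_1\times\dots\times\beta_N,\qquad \max\beta_i\le\min\beta_{i+1},$$
where the $\beta_i$ are nonempty faces of a common simplex. The smallest such simplex is the \emph{carrier} of the cell, and the direction $i$ is \emph{active} if $\dim\beta_i>0$. The map $(x_1,\dots,x_N)\mapsto\frac1N\sum x_i$ identifies $Y^{[N]}$ with a subdivision of $Y$. Its inverse reads barycentric coordinates as a distribution of mass on the ordered vertices and cuts it into $N$ consecutive equal parts.

\begin{lemma}\label{loads}
Suppose that each of at most $V^2$ objects is given a uniformly distributed address in a set of size at most $V^2$. Suppose that each address is a function of boundedly many members of a family of independent random variables, and that each variable affects at most $\Lambda$ objects. Then with probability $1-o(1)$, every address is given to $\lesssim \mu+\Lambda\log V$ objects, where $\mu$ is the average number.
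\end{lemma}

\begin{proof}
Divide the objects into $\lesssim\Lambda$ classes so that objects in the same class share no variable. Apply the Chernoff bound to each class and each address, and take a union bound.
\end{proof}

Next we describe manifolds obtained from $M$ by adding handles. A graph records the cores of the handles.

\begin{definition}
Let $Z$ be a closed connected triangulated $d$-manifold and $G$ a subgraph of its 1-skeleton. The pair $(Z,G)$ is a stabilization of $M$ if $Z$ contains disjoint bicollared $(d-1)$-spheres, called necks, with the following properties.
\begin{enumerate}
\item Cutting along the necks and capping with balls gives a disjoint union of $M$ and some $d$-spheres. We call these the parts.
\item Each neck meets $G$ transversely in one point, and these points are interior to distinct edges.
\item If $M$ is orientable, then so is $Z$, and $G$ meets each part in a tree. Otherwise $G$ meets each sphere in a tree, and meets the part $M$ in a connected graph with exactly one cycle, which reverses orientation.
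\end{enumerate}
\end{definition}

No bound is placed on the complexity of the necks. We may attach trees to the vertices of $G$, or trees with balls at their leaves, and still assume that the necks miss them. This is because an ambient isotopy fixing $G$ shrinks the added sets toward their points of attachment.

\begin{lemma}\label{cancel}
If $(Z,G)$ is a stabilization of $M$ whose triangulation belongs to a layout of side $R\ge1$, then $M$ has a layout of side $\lesssim R$.
\end{lemma}

The idea is to tie $G$ to a copy of the lattice graph. In the enlarged graph all handles can be cancelled by short cycles.

\begin{proof}
We may take the cube to be $[0,R]^n$ with $R$ an integer. For each lattice point $y$ in it, take a new $d$-sphere of bounded size mapped to $y$, with a marked vertex also called $y$. To join two vertices by a tube, we do a 0-surgery on small balls beside them. The tube contains a new neck, and a path of bounded length between the vertices which we regard as a new edge.

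Choose local orientations at the vertices of $G$. If $M$ is orientable, take them from an orientation of $Z$. Otherwise choose them to be preserved by all edges which cross no neck, except for one edge $e_*$ of the cycle in $M$. Orient the new spheres. Join neighboring lattice points by tubes, giving \emph{grid edges}. Join each vertex of $G$ to a lattice point nearest to its image, giving \emph{connectors}. Make all these tubes preserve the local orientations. If $M$ is not orientable, also join each $y$ to itself by an orientation-reversing tube, giving a loop $\ell_y$. The result is a manifold $Z^+$ with a layout, containing a graph $G^+$.

For an edge $e$ of $G$, let $\gamma_e$ be the closed path made of $e$, its two connectors, and a grid path of bounded length. If $e$ reverses the local orientations, insert one loop $\ell_y$ in $\gamma_e$. We now list some closed paths in order, and pair each with a neck.
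\begin{enumerate}
\item For each edge $e$ of $G$ which crosses a neck, pair $\gamma_e$ with that neck.
\item If $M$ is not orientable, let $\ell_x$ be the loop in $\gamma_{e_*}$. Take the lattice points $y\ne x$ in order of decreasing distance from $x$. For each, choose a neighbor $y'$ closer to $x$, and pair the path $\ell_y\cdot yy'\cdot\ell_{y'}\cdot y'y$ with the neck of $\ell_y$. Then pair $\gamma_{e_*}$ with the neck of $\ell_x$.
\item The remaining edges of $G$ form one tree in each part of $Z$. Root these trees and take their edges in order of decreasing distance from the root. Pair $\gamma_e$ with the neck of the connector at the far end of $e$.
\item Let $u_1,\dots,u_n$ be the coordinate vectors. The grid edges $[y,y+u_i]$ with $y_j=0$ for all $j>i$ form a spanning tree of the grid. Take the other grid edges in order of decreasing $\sum_j y_j$. For each, let $j$ be the largest index with $y_j>0$. Pair its neck with the unit square spanned by the edge and its translate by $-u_j$.
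\end{enumerate}
These paths have bounded length, preserve orientation, and pass boundedly often through each vertex. Each crosses its own neck once, and no later path crosses that neck.

By uniqueness of regular neighborhoods, we may assume that each neck meets the second derived neighborhood of $G^+$ in a cocore disk of its edge. Since $d\ge3$, we can realize the paths by disjoint circles in this neighborhood, using parallel copies of the edges joined by disjoint arcs near the vertices. A bounded subdivision suffices for this. Each circle preserves orientation, so it has a neighborhood $S^1\times D^{d-1}$. Do surgery on all the circles. Each surgery is a construction of bounded size, so the resulting manifold has a layout.

It remains to identify this manifold. If a circle crosses a neck once, a regular neighborhood of their union is a punctured $S^1\times S^{d-1}$. Surgery on the circle turns it into a ball, and so does cutting and capping along the neck. This is handle cancellation \cite[Chapter 6]{RS}. The later circles miss the neighborhood. So we may replace the surgeries, one at a time and in order, by cuts along their necks. The unpaired necks belong to a spanning tree of the grid and to one connector for each part of $Z$. They join $M$ and a collection of spheres in the pattern of a tree, so the manifold is $M$.
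\end{proof}

\section*{\centering Collapsing a manifold at two scales}

In this section we prove the following lemma. The vertices in one cluster will later be placed close together. So the lemma says that only $\lesssim V$ simplices will be large in $k$ or more directions, and that none of these has dimension $d$.

\begin{lemma}\label{twoscale}
Let $M$ be as in Theorem \ref{layout}, and let $\delta=\frac1{10n}$. There are a bounded-degree stabilization $(X',G')$ of $M$, a surjective simplicial map $\pi:X'\to B$ with boundedly many vertices over each vertex, and a partition of the vertices of $B$ into clusters, such that:
\begin{enumerate}
\item $B$ has $\lesssim V^{1+\delta}$ vertices, and each cluster has $\lesssim V^\delta$ vertices.
\item Call a simplex of $B$ long if it meets more than $k$ clusters. There are $\lesssim V$ long simplices, and they have dimension at most $k+1$.
\end{enumerate}
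\end{lemma}

We start with the large scale. Let $N$ be a large integer, to be chosen in terms of $n$, and set $\rho=\lceil V^{1/(N+d+2)}\rceil$.

\begin{lemma}\label{coarse}
There are a bounded-degree stabilization $(X,G)$ of $M$ with $\lesssim V$ simplices, and a simplicial map $f$ from $X$ onto a complex $K$ of dimension at most $d-1$, with $\lesssim\rho^{d+2}$ vertices over each vertex.
\end{lemma}

\begin{proof}
Let $\Delta$ be the simplex with $\rho$ vertices, and give $U=\Delta^N$ the product cell structure. It has $\rho^N$ vertices, and for $j\le d+2$ each lies in $\lesssim\rho^j$ cells of dimension $j$. Send the vertices of $M$ to vertices of $\Delta$ independently at random, and do this $N$ times. This defines simplicial maps $f_1,\dots,f_N:M\to\Delta$, and their product sends each cell of $M^{[N]}$ onto a cell of $U$. By Lemma \ref{loads} we may assume that each vertex of $U$ has $\lesssim V/\rho^N+\log V\lesssim\rho^{d+2}$ vertices over it.

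Let $z$ be the image of the fundamental cycle, with coefficients in $\ZZ$ if $M$ is orientable and in $\ZZ/2$ otherwise. Define the \emph{load} of a chain as the maximum, over vertices of $U$, of the sum of the absolute values of its coefficients on the cells at that vertex. Then $z$ has load $\lesssim\rho^{d+2}$. We claim that $z=\partial c$ for a chain $c$ of load $\lesssim\rho^{d+2}$.

Over $\ZZ/2$ any filling will do. Over $\ZZ$ we round a real filling, as in \cite{CDMW}. On real chains of $\Delta$, let $H$ be the average of the operators which cone to a vertex. Let $\alpha$ send each vertex to the average of all vertices, and vanish in positive degrees. Then $\partial H+H\partial=1-\alpha$. Applied to one factor of $U$, the operator $\alpha$ does not increase loads, and $H$ at most doubles them. So
$$c_0=\sum_{i=1}^N\big(\alpha^{\otimes(i-1)}\otimes H\otimes1^{\otimes(N-i)}\big)z$$
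is a real filling of load $\lesssim\rho^{d+2}$. Take any integral filling $c_1$ and write $c_0-c_1=\partial b$. Then $c=c_1+\partial\lfloor b\rfloor$ is an integral filling. It differs from $c_0$ by the boundary of a $(d+2)$-chain with coefficients in $[0,1)$, which proves the claim.

For each $(d+1)$-cell $e$, take $|c_e|$ copies of the sphere $\partial e$. There are $\lesssim\rho^{N+d+2}\lesssim V$ spheres in all. Let $P$ be their disjoint union with $M^{[N]}$, oriented in the orientable case so that its fundamental cycle maps to zero. The map on cells induces a simplicial map from the barycentric subdivision of $P$ to that of $U$. The $d$-simplices of $P$ over each $d$-simplex $\theta$ can now be paired off, with opposite signs in the orientable case.

For each pair, remove the two open simplices and attach $\partial\theta\times[0,3]$ along their boundaries. Triangulate it as a product with three layers and map it to $\partial\theta$ by projection. This is a 0-surgery with neck $\partial\theta\times\{3/2\}$, and after all of them the image has dimension at most $d-1$. Let $X$ be the component which contains the part $M$. Let $G$ consist of a spanning tree in each part and one path $\{v\}\times[0,3]$ for each pair. If $M$ is not orientable, add an edge of $M$ which closes an orientation-reversing cycle.
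\end{proof}

Near a $k$-simplex of $K$, the manifold $X$ is the product of that simplex with a surface. We will retriangulate these surfaces so that they look like paths. The change takes place over the $(k-1)$-skeleton of $K$, where we can afford a polynomial cost. The next two lemmas show that a polynomial cost is enough.

\begin{lemma}\label{degree}
Let $Q$ be a compact triangulated 3-manifold with $t$ simplices whose boundary has bounded degree. Then $Q$ has a bounded-degree triangulation with $\lesssim t^{O(1)}$ simplices and the same boundary.
\end{lemma}

\begin{proof}
We first fill a bounded-degree triangulated 2-sphere $S$ with $\lesssim t$ simplices. By \cite{FPP}, the complement of one triangle has a straight-line drawing on a planar grid of side $\lesssim t$. Take the drawing as the base of a lattice tetrahedron $\Theta$ of diameter $\lesssim t$. Then $\partial\Theta$ carries a copy $S'$ of $S$ with one triangle subdivided. Disjoint simplices of $S'$ are at distance $\gtrsim t^{-O(1)}$. So after scaling by a polynomial factor, each unit cube of $\RR^3$ meets boundedly many simplices of $S'$.

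Apply Lemma \ref{refine} to $\Theta$ with this family of simplices. Apply it also to a triangulated collar $S'\times[0,1]$, mapped linearly to $\RR^3$ by the inclusion at one end and a constant at the other. The two triangulations induced on $\partial\Theta$ have a common bounded subdivision, and the free end of the collar is a bounded subdivision of $S$. Adding collars, we get a bounded-degree ball of polynomial size with boundary $S$.

For general $Q$, take the dual cell decomposition, including the dual cells in $\partial Q$. Each of its vertices lies in at most four 3-cells. Subdivide its edges and its boundary 2-cells barycentrically. Triangulate each remaining 2-cell by a collar around a zigzag of diagonals, which has bounded degree. Fill the 3-cells as above, and use one more collar to undo the subdivision of $\partial Q$.
\end{proof}

For each triangulated circle, fix a bounded-degree annulus joining it to the boundary of a triangle, of size comparable to the length of the circle. Such an annulus is obtained from a collared zigzag disk by removing an interior triangle.

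\begin{lemma}\label{surface}
Let $L$ be a compact bounded-degree triangulated surface with $s$ simplices. Then $L\times[0,1]$ has a bounded-degree triangulation with $\lesssim s^{O(1)}$ simplices, equal to $L$ on the bottom and to the fixed annuli on the sides, whose top $L'$ has the following properties. It has $\lesssim s$ simplices, and it has a simplicial map to a disjoint union of paths, with boundedly many vertices over each vertex, which collapses the boundary circles to distinct vertices.
\end{lemma}

\begin{proof}
We may assume that $L$ is connected. Let $L^+$ be its union with the annuli. By the classification of surfaces, $L^+$ is homeomorphic to a connected sum, arranged in a row, of a sphere and $\lesssim s$ tori, projective planes and disks. Giving the summands fixed triangulations defines $L'$. Sending each vertex to the index of the first summand containing it defines the map to a path.

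Identify $L'$ with $L^+$, simplicially on the boundary and in general position elsewhere. Remove small disks around the interior vertices of both triangulations, so that their interior edges become two systems of $\lesssim s$ arcs. By \cite{MSTW}, given two systems of $m_1$ and $m_2$ noncrossing arcs on any compact surface, one can be moved by a homeomorphism fixing the boundary pointwise so that there are $O((m_1+m_2)^4)$ crossings. So after changing the identification, $L^+$ and $L'$ have a common subdivision of size $\lesssim s^4$ which does not subdivide the boundary.

Put this subdivision in the middle of $L^+\times[0,1]$, put $L^+$ and $L'$ at the ends, and extend by coning. The side annuli have bounded size, and we absorb them into $L'$. Now apply Lemma \ref{degree}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{twoscale}]
Take $f:X\to K$ from Lemma \ref{coarse}, and write $f_v$ for the barycentric coordinate of $f$ at a vertex $v$ of $K$. For a simplex $\sigma$ of $K$, let
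$$L_\sigma=\{x\in X: f_v(x)=\max_{v'}f_{v'}(x)\text{ for all }v\in\sigma\}.$$
This is the preimage of the cone dual to $\sigma$. It is a manifold of dimension $d-\dim\sigma$, and its boundary is the union of the $L_\tau$ with $\tau\supsetneq\sigma$ \cite{C}. Triangulate the $L_\sigma$ compatibly by a bounded subdivision of $X$, and let $s_\sigma$ be their sizes. Then
\begin{equation}\label{sizes}
\sum_\sigma s_\sigma\lesssim V,\qquad \sum_{\sigma\ni v}s_\sigma\lesssim\rho^{d+2}\quad\text{for each vertex }v.
\end{equation}

We first make the product structure explicit. Let $\widehat X=\bigcup_\sigma\sigma\times L_\sigma\subset K\times X$. Let $X_-$ be the union of the terms with $\dim\sigma<k$, and $X_+$ the union of the others. Their intersection is
$$W=\bigcup_{\dim\sigma=k}\partial\sigma\times L_\sigma.$$
For $0<t<1$ define $h:\widehat X\to X$, in barycentric coordinates, by
$$h(y,x)_u=x_u\Big(1-t+\frac{t\,y_{f(u)}}{\max_v f_v(x)}\Big).$$
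If $z=h(y,x)$ then $f(z)=(1-t)f(x)+ty$. Conversely, given $z$ there is a unique $\lambda>0$ with $\sum_v(f_v(z)-\lambda)_+=t$. The equations $ty_v=(f_v(z)-\lambda)_+$ and $(1-t)\max_v f_v(x)=\lambda$ then recover $(y,x)$. So $h$ is a homeomorphism.

The cells of $\widehat X$ are the sets $\sigma\times(L_\tau\cap\theta)$, where $\theta$ is a simplex of $X$ and $\sigma\subset\tau\subset f(\theta)$. The image of this cell is the subset of $\theta$ on which $f_v\ge\lambda$ for $v\in\sigma$, $f_v=\lambda$ for $v\in\tau\setminus\sigma$, and $f_v\le\lambda$ otherwise. Here $\lambda=(\sum_{v\in\sigma}f_v-t)/(\dim\sigma+1)$, so the image is a convex polytope. Hence $\widehat X$ is isomorphic as a complex to a subdivision of $X$, and we identify them by a PL homeomorphism. Under this identification $W$ is the level set at height $t$ of the PL function $\sum_v(f_v-f_{(k+1)})_+$, where $f_{(k+1)}$ is the $(k+1)$-st largest coordinate. For generic $t$ it is therefore bicollared, and $G$ meets the bicollar in vertical segments.

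Let $X'$ be obtained by inserting $W\times[0,1]$ between $X_-$ and $X_+$, so that $X'$ is PL homeomorphic to $X$. When $\dim\tau=k+1$, triangulate $L_\tau\times[0,1]$ by the fixed annuli, with top $L'_\tau$. When $\dim\sigma=k$, triangulate $L_\sigma\times[0,1]$ by Lemma \ref{surface}, with top $L'_\sigma$. Taking products with simplices of $K$ gives a cell structure of bounded degree on
$$X'=X_-\ \cup\bigcup_{\dim\sigma=k}\partial\sigma\times\big(L_\sigma\times[0,1]\big)\ \cup\bigcup_{\dim\sigma\ge k}\sigma\times L'_\sigma.$$

If $d\ge4$, then $G$ misses $X_+$ and we set $G'=G$. If $d=3$, then $G$ meets $X_+$ in segments $\sigma\times\{x\}$, where $\sigma$ is an edge and $x$ is an interior vertex of $L_\sigma$. We may assume that the stars of these vertices are disjoint disks in the interior of $L_\sigma$. Remove them before applying Lemma \ref{surface}, and then put back cylinders of bounded size in which the arcs $\{x\}\times[0,1]$ are subcomplexes. Let $G'$ be $G$ extended across $W\times[0,1]$ by these arcs. In both cases $(X',G')$ is homeomorphic to $(X,G)$. Triangulate $X'$ by barycentric subdivision.

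For $\dim\sigma=k$, let $I_\sigma$ be the union of paths to which $L'_\sigma$ maps. For $\dim\tau=k+1$, let $I_\tau$ be the set of components of $L'_\tau$. It embeds in $I_\sigma$ for each facet $\sigma$ of $\tau$. So the products $\sigma\times I_\sigma$ with $\dim\sigma\ge k$ glue to a complex of dimension at most $k+1$. The cells of $X_+$ map to its cells, with boundedly many over each. Identify two vertices of $X'$ if they are barycenters of cells of $X_+$ with the same image. This defines $\pi:X'\to B$, where the simplices of $B$ are the images of those of $X'$.

Order the vertices of $K$. Each cell of $X'$ is a product $\sigma\times c$ with $\sigma$ a simplex of $K$. Put the image of its barycenter in the cluster labeled by the least vertex of $\sigma$. By \eqref{sizes}, a cluster has $\lesssim\rho^{O(1)(d+2)}$ vertices, and $B$ has $\lesssim V\rho^{O(1)(d+2)}$ vertices. This gives the first property when $N$ is large. A simplex inside $\sigma\times c$ meets at most $\dim\sigma+1$ clusters. So long simplices come only from $X_+$, which has $\lesssim V$ cells and whose image has dimension at most $k+1$. This gives the second property.
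\end{proof}

\section*{\centering The main theorem for thick embeddings}

Take $\pi:X'\to B$ from Lemma \ref{twoscale}, and order the vertices of $B$ so that each cluster is an interval. Suppose each vertex $v$ is given a position $p(v)\in\ZZ^n$. Extend the coordinates $p_i$ linearly over $B$, and define $F$ on $B=B^{[n]}$ by
$$F(x_1,\dots,x_n)=(p_1(x_1),\dots,p_n(x_n)).$$
This map sends each cell affinely onto a box with sides parallel to the axes. A cell which lies in a long simplex and has $k+1$ active directions is a product of edges, and we call it a \emph{top cube}. The next lemma says that we can make $F$ sparse away from the top cubes.

\begin{lemma}\label{place}
The positions can be chosen in $[0,R]^n$, with $R\lesssim V^{\frac1{n-k}}$, so that the cells other than top cubes have bounded overlap. Moreover, consider the facets of top cubes which have $k$-dimensional image. The $k$-planes spanned by these images, counted with multiplicity, have bounded overlap.
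\end{lemma}

\begin{proof}
Set $m=n-k\ge3$. For a large constant $A$, let
$$w=\lceil V^{2\delta}\rceil,\qquad r=\lceil (AV)^{1/m}/w\rceil,\qquad R=wr.$$
Note that $r\gtrsim V^{8\delta}$. We take $p(v)=w\,a(v)+a'(v)$, where $a(v)\in\{0,\dots,r-1\}^n$ depends only on the cluster of $v$, and $a'(v)\in\{0,\dots,w-1\}^n$.

To each cell $\beta_1\times\dots\times\beta_n$ other than a top cube we assign two sets of directions. If the cell lies in a long simplex, call it long, and let $J=J'$ be a set of size $k$ containing its active directions. Otherwise call it short. Its carrier then meets at most $k$ clusters, so at most $k-1$ of the $\beta_i$ meet more than one cluster. Let $J$ be a set of size $k-1$ containing these directions, and let $J'$ be a set of size $d$ containing the active directions. The \emph{coarse address} of a cell consists of $J$, $J'$ and the numbers $a_i(\beta_i)$ for $i\notin J$. Its \emph{fine address} consists of the numbers $a'_i(\beta_i)$ for $i\notin J'$.

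Choose $a$ uniformly and independently on the clusters. There are $\lesssim V$ long cells and $\lesssim V^{1+\delta}$ short ones, and each cluster affects $\lesssim V^\delta$ cells. Apply Lemma \ref{loads} for each pair $(J,J')$. We can fix $a$ so that the number of cells with any given coarse address is
$$\lesssim \frac{w^m}A+V^\delta\log V\ \text{ for long cells},\qquad \lesssim\frac{V^\delta w^m}r+V^\delta\log V\ \text{ for short cells}.$$
The implied constants do not depend on $A$.

Now choose $a'$ uniformly and independently on the vertices. For two cells with disjoint carriers and the same coarse address, consider the bad event that their fine addresses agree. It has probability $w^{-m}$ for long cells and $w^{-(m-2)}$ for short cells. Since $B$ has bounded degree, the bad events which share a variable with a given one have total probability
$$\lesssim\frac1A+\frac{V^\delta w^2}r+\frac{V^\delta\log V}w=\frac1A+o(1).$$
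For large $A$ and $V$ this total is below $1/8$. By the asymmetric Lov\'asz local lemma we can avoid all bad events.

Cells with the same two addresses now have pairwise intersecting carriers, so there are boundedly many of them. If the image of a cell meets a given unit cube, there are boundedly many possibilities for its addresses. For a long cell the same is true if the $k$-plane through its image in the directions $J$ meets the cube. This proves both statements.
\end{proof}

We can now carry out the stacking described in the introduction.

\begin{proof}[Proof of Theorem \ref{layout}]
Map $X'$ to $\RR^n$ by $F\circ\pi$. This map is affine on the cells of a bounded subdivision. A top cube whose image is degenerate has the same image as one of its facets, so such cubes have bounded overlap.

Let $c$ be any other top cube. It maps bijectively to a box $b$ in a coordinate $(d-1)$-plane. Let $b^-$ be obtained by moving each facet of $b$ inward by $1/4$, and let $c^-\subset c$ be the corresponding cube. The carrier $\beta$ of $c$ is a long $(d-1)$-simplex, so it is maximal in $B$. Hence each $(d-1)$-simplex of $X'$ over $\beta$ lies in two $d$-simplices over $\beta$, and each of those has two facets over $\beta$. It follows that $\pi^{-1}(c^-)$ is isomorphic as a complex to the product of $c^-$ with boundedly many circles of bounded length.

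List the components of all these preimages as $T_j\cong b_j^-\times S^1$, and let $X^\circ$ be $X'$ with their interiors removed. It is connected, because $d\ge3$, and it contains $G'$. The set $b_j\setminus b_j^-$ lies within distance 1 of the facets of $b_j$. So Lemmas \ref{place} and \ref{refine} give a layout of $X^\circ$ in which $G'$ is a subgraph.

For each coordinate $(d-1)$-plane which contains some $b_j$, let $\Pi$ be its intersection with $[-2,R+2]^n$. Let $S_\Pi=\partial(\Pi\times[0,1]^2)$. This is a $d$-sphere, which we map to $\Pi$ by projection. We work in one of its faces $\Pi\times[0,1]$. Give the indices $j$ with $b_j\subset\Pi$ distinct heights $h_j\in(\frac12,1)$. For small $\eta>0$ set
$$O_j=(b_j\setminus\operatorname{int}b_j^-)\times[h_j-\eta,h_j+\eta],\qquad P_j=b_j^+\times[h_j-2\eta,h_j+2\eta],$$
where $b_j^+$ is $b_j$ with its facets moved outward by $1/4$. The $P_j$ are disjoint balls, and $O_j\cong\partial b_j^-\times D^2$ is a standard neighborhood of an unknotted $(d-2)$-sphere in $P_j$.

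The balls $P_j$ need not have bounded overlap, and we will not make them subcomplexes. The sets $O_j$ do have bounded overlap, and so do the spheres $S_\Pi$. By Lemma \ref{refine}, the disjoint union of the $S_\Pi$ with the interiors of the $O_j$ removed has a layout. Glue it to $X^\circ$ by the identifications
$$\partial T_j\cong\partial b_j^-\times S^1\cong\partial O_j,$$
and call the result $Z$. If $M$ is orientable, choose the directions of the circles so that $Z$ is orientable. Each identification can be taken to be linear on boundedly many simplices and to move images a bounded distance. So $Z$ has a layout of side $R+4$.

Recall the standard decomposition
$$S^d=(S^{d-2}\times D^2)\cup(D^{d-1}\times S^1).$$
It shows that the identification of boundaries extends to a homeomorphism from $P_j\setminus\operatorname{int}O_j$ to the complement of an open ball in $T_j$. Thus $Z$ is obtained from $X'$ and the spheres $S_\Pi$ by one 0-surgery for each $j$, with neck $\partial P_j$.

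It remains to extend $G'$ through these necks. Let $x_1$ be one of the coordinates on $\Pi$. Let $z_j\in\partial O_j$ be the point at height $h_j$ over the corner of $b_j$ with the smallest coordinates. Join $z_j$ to the wall $\{x_1=-1\}$ by a segment in the $x_1$ direction, and continue down to height $1/4$. Add a spanning tree of the lattice graph in this wall at height $1/4$. The union is a tree in $S_\Pi$ which crosses each $\partial P_j$ once. Since $k\ge1$, the horizontal segment from $z_j$ projects into the plane of a facet of $b_j$. So all these segments have bounded overlap by Lemma \ref{place}, and we can include them when we apply Lemma \ref{refine}.

Finally, connect the points $z_j$ to $G'$ by a forest in the 1-skeleton of $X^\circ$, each tree of which meets $G'$ once. Seen in $X'$, we have attached to $G'$ some trees which end in the balls of the new 0-surgeries. So the old necks can be pushed off them. With the enlarged graph, $Z$ is a stabilization of $M$, and Lemma \ref{cancel} finishes the proof.
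\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a layout $F$ of $M$ from Theorem \ref{layout}, and round the images of its vertices to lattice points. The smooth structure of $M$ is a smoothing of the underlying PL manifold. Say that a structure on $M$ has \emph{finite type} if its restrictions to subcomplexes of bounded size come from a finite list of models which does not depend on $M$. Maps to $\RR^n$ are considered up to lattice translation. We label the vertices from a bounded set so that nearby vertices get different labels. This lets us make choices model by model.

We first arrange that the smoothing has finite type. Use the handle decomposition given by the second derived subdivision, and suppose that the smoothing has finite type near the handles of index less than $j$. By smoothing theory \cite{HM}, its extensions over a $j$-handle are classified, up to concordance relative to the attaching region, by $\pi_j(PL/O)$. This group is finite \cite{KeM,Ce}. For each model and each class, fix a representative in advance. By concordance extension, we can replace the smoothing of $M$ by a concordant one which agrees with these representatives near the $j$-handles. Continue through $j=d$. Concordant smoothings are diffeomorphic \cite{HM}, so the diffeomorphism type has not changed.

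Choose a smooth partition of unity $\{\phi_v\}$ of finite type, subordinate to the open stars, and let $F_0=\sum_v\phi_vF(v)$. For a unit cube $Q$, let $5Q$ be the concentric cube of side 5. The compact set $M_Q=F_0^{-1}(5Q)$ meets boundedly many simplices. Color the unit cubes with boundedly many colors, so that cubes of the same color are far apart.

Take the colors in turn. For each cube $Q$ of the current color, perturb the map near $M_Q$ so that it embeds a neighborhood of $M_Q$. Since $n\ge2d+1$, Whitney's theorem gives such perturbations which are arbitrarily small in $C^1$. Take them small enough to preserve the embeddings obtained earlier, and to keep the total displacement below $1/10$. Only finitely many models occur at each stage, and we fix one perturbation for each. So the map keeps finite type.

The final map is an embedding. Up to translation, its image has one of finitely many forms near each unit cube. Hence its normal exponential map is an embedding on vectors of length at most some $c(n,D)>0$. Scaling by $1/c(n,D)$ proves the theorem.
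\end{proof}

\section*{\centering Manifolds for which the bound is sharp}

In this section we prove Theorem \ref{lower}. Constants may now depend on the fixed spaces $K_0$ and $M_0$ and on the prime $p$ below, but not on the covers. Write $|a|$ for the size of the support of a cochain $a$. We use the existence of cosystolic expanders, proved by Evra and Kaufman \cite{EK} over $\ZZ/2$ and by Kaufman and Mass \cite{KM} for general coefficients; see also \cite{DD}.

\begin{theorem*}
For each $k\ge1$ there is a finite connected $k$-dimensional simplicial complex $K_0$, with connected covers $K_i$ of finite degrees $V_i\to\infty$, such that the following hold for each prime $p$ and each $0\le j<k$.
\begin{enumerate}
\item A cocycle in $C^j(K_i;\ZZ/p)$ with nonzero cohomology class has support of size $\gtrsim V_i$.
\item Each coboundary $b\in C^{j+1}(K_i;\ZZ/p)$ has a primitive $a$ with $|a|\lesssim|b|$.
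\end{enumerate}
\end{theorem*}

One takes for $K_0$ the $k$-skeleton of a compact quotient of a sufficiently thick affine building of type $\widetilde A_{k+2}$ by a torsion-free lattice. The cited criteria apply uniformly to its finite covers, and the lattice is residually finite.

The next lemma converts chains in a $d$-manifold to cochains in $K_i$, as Poincar\'e duality would if $K_i$ were a subcomplex of the manifold. Let $\mathbf 1$ denote the constant 0-cochain.

\begin{lemma}\label{realize}
Let $\Gamma=\pi_1(K_0)$. There are a closed connected oriented negatively curved triangulated $d$-manifold $M_0$, a surjection $\pi_1(M_0)\to\Gamma$, and an integer $q\ne0$ with the following property. If $M_i$ is the cover of $M_0$ corresponding to $K_i$, there is a chain map
$$\Phi:C_*(M_i;\ZZ)\to C^{d-*}(K_i;\ZZ)$$
which sends each simplex to a cochain of bounded support, and sends the fundamental cycle to $q\mathbf1$.
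\end{lemma}

\begin{proof}
Let $A_j$ be the group of finitely supported $(d-j)$-cochains on the universal cover of $K_0$. Then $A$ is a chain complex of free $\ZZ\Gamma$-modules in degrees $2$ through $d$. Its coinvariants under $\pi_1(K_i)$ form the complex $C^{d-*}(K_i)$. In particular the hyperhomology group $H_d(\Gamma;A)$ is $H^0(K_0)$, which is generated by $\mathbf 1$.

Let $\mathcal E$ be the simplicial abelian group corresponding to $A$ under the Dold--Kan equivalence. It is connected. Let $C$ be the normalized chain complex of its underlying simplicial set. Evaluating formal sums gives a surjective $\Gamma$-equivariant chain map $\epsilon:C\to A$. On homology, $\epsilon$ is left inverse to the Hurewicz map.

We claim that $H_d(\Gamma;C\otimes\QQ)\to H_d(\Gamma;A\otimes\QQ)$ is onto. The Pontryagin ring $H_*(\mathcal E;\QQ)$ is the free graded-commutative algebra on $\pi_*(\mathcal E)\otimes\QQ$. So the map $\psi$ induced by doubling in $\mathcal E$ acts as $2^l$ on products of $l$ generators. Also $\epsilon\psi=2\epsilon$. If $J$ is the kernel of $\epsilon\otimes\QQ$, it follows that $H_*(J)$ is the sum of the eigenspaces with $l\ne1$. So $\psi-2$ is a quasi-isomorphism of $J$, and hence is invertible on $H_*(\Gamma;J)$. The connecting map
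$$H_d(\Gamma;A\otimes\QQ)\to H_{d-1}(\Gamma;J)$$
commutes with $\psi-2$, which is zero on its source. So the connecting map vanishes, and the claim follows.

Now $H_*(\Gamma;C)$ is the homology of the Borel construction $E=(E\Gamma\times|\mathcal E|)/\Gamma$. By the claim and Thom's theorem on representing homology classes, there is a closed oriented smooth $d$-manifold with a map to $E$ whose fundamental class is sent to $q\mathbf1$ for some $q\ne0$. After 0-surgeries, we may assume that it is connected and that its fundamental group maps onto $\Gamma$. By Ontaneda's theorem \cite{O}, it receives a map of degree one from a closed connected manifold $M_0$ with sectional curvatures at most $-1$. Such a map is onto on fundamental groups.

Triangulate $M_0$. The map $M_0\to E$ and the evaluation $\epsilon$ give an equivariant chain map from the $\Gamma$-cover of $M_0$ to $A$. Let $\Phi$ be the induced map on $\pi_1(K_i)$-coinvariants. The supports are bounded because there are finitely many orbits of simplices. The fundamental cycle goes to $q\mathbf1$ because $\Phi$ commutes with transfer.
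\end{proof}

We finish by combining straightening, as in \cite{GG}, with Gromov's overlap argument \cite{G,DKW}.

\begin{proof}[Proof of Theorem \ref{lower}]
Use coefficients in $\ZZ/p$, for a prime $p$ which does not divide $q$. Suppose that $M_i$ is embedded with retraction thickness 1 in a ball of radius $R$. Then $R\ge1/2$, since otherwise its convex hull would retract to it. Set $t=R^{n-k}$. We must show that $t\gtrsim V_i$.

Take a cubical grid of side $1/(2\sqrt n)$. The cubes which meet $M_i$ lie in its unit neighborhood, and in their union the class of $M_i$ is represented by a cubical cycle $z$. For each cell $y$ of the dual grid in $\RR^k$, intersect $z$ with $y\times\RR^{n-k}$. This gives a chain of dimension $\dim y+2$ made of $\lesssim t$ cubes. Triangulate these chains compatibly, retract them to $M_i$, and straighten their simplices. A straight simplex of dimension at least 2 has bounded volume when the curvature is at most $-1$ \cite{IY}. So with suitable signs we get Lipschitz chains $s(y)$ of mass $\lesssim t$, with $\partial s(y)=s(\partial y)$. They vanish when $y$ is far away, and their sum over the $k$-cells represents $[M_i]$.

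By the deformation theorem \cite{FF,W}, a Lipschitz chain $c$ with simplicial boundary can be written as $P+\partial Q$, where $P$ is simplicial and both $P$ and $Q$ have mass $\lesssim\operatorname{mass}(c)+\operatorname{mass}(\partial c)$. The constant is uniform over the covers. By induction on $\dim y$, we write
$$s(y)-Q(\partial y)=P(y)+\partial Q(y),$$
with $P(y)$ simplicial and all masses $\lesssim t$. This is possible because the left side has boundary $P(\partial y)$. The sum of the $P(y)$ over the $k$-cells is the fundamental cycle. So the cochains $b(y)=\Phi(P(y))\in C^{k-\dim y}(K_i)$ vanish when $y$ is far away and satisfy
$$\mathrm{d}b(y)=b(\partial y),\qquad |b(y)|\lesssim t,\qquad\sum_{\dim y=k}b(y)=q\mathbf1,$$
where $\mathrm{d}$ is the coboundary operator.

Suppose that $t/V_i$ is smaller than a suitable constant. For $\dim y<k$ we construct cochains $a(y)$, vanishing when $y$ is far away, with
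$$\mathrm{d}a(y)=b(y)-a(\partial y),\qquad |a(y)|\lesssim t.$$
If $y$ is a vertex, then $b(y)$ is a coboundary, because $y$ is joined by a path to a distant vertex. If $0<\dim y<k$, then $b(y)-a(\partial y)$ is a cocycle with support of size $\lesssim t$, so it is a coboundary by the first expansion property. In both cases the second property supplies $a(y)$.

If $\dim y=k$, then $b(y)-a(\partial y)$ is a 0-cocycle with small support, so it is zero. Summing over the $k$-cells gives $q\mathbf1=0$, which is false modulo $p$. Hence $R^{n-d+2}=t\gtrsim V_i$.
\end{proof}

\end{document}
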